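\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\area}{\operatorname{area}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The sharp waist conjecture for scalar curvature]{A counterexample to the sharp waist conjecture for scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n \geq 3$. All homology and cohomology groups have coefficients in $\mathbb{Z}_2$. A \textit{slicing} of $M$ consists of
\begin{itemize}
\item a simplicial map $F: X \to Q$ of finite complexes, where $\dim Q \leq n-2$ and each fiber $X_q = F^{-1}(q)$ has dimension at most two;
\item a continuous map $f: X \to M$, smooth on each closed simplex, such that $[M] \in f_* H_n(X)$.
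\end{itemize}
The \textit{waist}, or slicing area, of $(M,g)$ is
\begin{equation}
\label{definition.of.W}
\mathscr{W}(M,g) = \inf \, \sup_{q \in Q} \, \area(f|_{X_q}),
\end{equation}
where the infimum runs over all slicings and area is counted with multiplicity. The unit sphere has waist $4\pi$. This is a form of the waist inequality of Almgren \cite{Almgren} and Gromov \cite{Gromov-waist}; see also Proposition \ref{waist} below.

Gromov conjectured that a manifold with scalar curvature $R_g \geq n(n-1)$ can be sliced by surfaces of bounded area, and suggested that the optimal bound should be $4\pi$ (see \cite{Gromov-dozen}, Section 3, and \cite{Gromov-lectures}, Section 3.10). If one measures entire level sets of real-valued functions, there is no bound even for $n=3$, by the tree-like examples of Montezuma \cite{Montezuma}. For this reason, $Q$ is allowed to be an arbitrary complex in (\ref{definition.of.W}). The components of a level set can then be counted separately, and further restrictions on $X$ or $Q$ can only increase the infimum.

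We show that the sharp form of the conjecture is false in high dimensions.

\begin{theorem}
\label{theorem.1}
There are constants $c>0$ and $n_0$ with the following property. For each $n \geq n_0$, there is a closed Riemannian $n$-manifold $(M,g)$ such that
\[R_g > n(n-1) \qquad \text{and} \qquad \mathscr{W}(M,g) \geq 4\pi + c.\]
\end{theorem}

The manifolds in Theorem \ref{theorem.1} are of the form $S^m \times \RP^k \times S^1$. With a smaller gap, the conjecture fails on every manifold of large dimension to which it applies.

\begin{theorem}
\label{theorem.2}
Let $n$ be sufficiently large, and let $M$ be a closed connected $n$-manifold which admits a metric of positive scalar curvature. Then $M$ carries a metric $g$ such that
\[R_g > n(n-1) \qquad \text{and} \qquad \mathscr{W}(M,g) \geq 4\pi \Big (1+\frac{5}{n} \Big ).\]
In particular, the round metric does not maximize $\mathscr{W}(S^n,g) \, \inf R_g$.
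\end{theorem}

The situation is different on the three-sphere. Marques and Neves \cite{Marques-Neves} proved that a metric on $S^3$ with $R_g \geq 6$ and positive Ricci curvature has min-max width at most $4\pi$. Without the assumption on the Ricci curvature, there is still a Morse function whose regular level sets have components of area at most $4\pi+\eps$ (see \cite{Gromov-lectures} and \cite{Liokumovich-Maximo}). Liokumovich and Maximo \cite{Liokumovich-Maximo} obtained a non-sharp bound for all closed three-manifolds, and Liokumovich and Wang \cite{Liokumovich-Wang} treated the non-compact case. The companion conjecture, with diameter in place of area, is established in all dimensions in the recent preprint \cite{OpenAI}. Our constants are not explicit. We do not decide the sharp conjecture for small $n \geq 4$, nor whether $\mathscr{W}(M,g)$ is bounded by some constant depending on $n$.

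Here is an outline of the proof of Theorem \ref{theorem.1}. We consider a long band $S^m \times \RP^k \times I$. At one end, the sphere has radius slightly less than $1$, and the projective space is very large. At the other end, the sphere has radius slightly greater than $1$, and the projective space is small enough to supply the missing scalar curvature. An efficient slicing has to use nearly great two-spheres in $S^m$ at the first end, but cannot afford them at the second. A slice of this kind has so little area to spare that, up to a small error, it has exactly two lifts to $S^m \times S^k$. These lifts form a double cover of the corresponding set of parameters. As a result, $\RP^k$ would bound in $\RP^\infty$, which is absurd.

The main tool is a stability theorem for the waist of the sphere, with constants independent of the dimension. Its proof uses conformal dilations, as in the work of Hersch \cite{Hersch} and Li and Yau \cite{Li-Yau}, and averages involving Busemann functions, as in \cite{Besson-Courtois-Gallot}. The double cover is obtained from random hyperplane sections by a majority argument of the kind used in coboundary expansion \cite{Linial-Meshulam}. To prove Theorem \ref{theorem.2}, we take $k=3$, cap off the band, and apply the surgery theorem of Gromov and Lawson \cite{Gromov-Lawson}.

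\section{Proof of Theorem \ref{theorem.1}}

Spheres and projective spaces have curvature $1$ unless stated otherwise. The letter $C$ denotes absolute constants; in particular, these do not depend on any dimension.

The area of $X_q$ need not be continuous in $q$, and we begin by removing this difficulty. A \textit{family of surfaces} in a manifold consists of a piecewise linear map $F: X \to Q$ of compact polyhedra with fibers of dimension at most two, a piecewise smooth map $f$ from $X$ to the manifold, and a weakly continuous family of two-dimensional varifolds $V_q$, such that $V_q$ dominates the varifold of $f|_{X_q}$. Here a varifold is simply a finite measure on the bundle of tangent two-planes. We write $\|V_q\|$ for its total mass.

\begin{lemma}
\label{regularization}
If $\mathscr{W}(M,g) < A$, then there is a family of surfaces in $M$ with $\dim Q \leq n-2$, $[M] \in f_* H_n(X)$, and $\|V_q\| \leq A$ for all $q$.
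\end{lemma}

\textbf{Proof.}
Start with a slicing whose slices have area at most $A$. For a closed simplex $\sigma$ of $Q$ with vertices $v_i$, let $X^\sigma$ be the union of the closed simplices $\Delta$ which map onto $\sigma$. Put $\Delta_i = \Delta \cap F^{-1}(v_i)$. For $q = \sum q_i v_i$, the set $\Delta \cap X_q$ is parametrized by
\begin{equation}
\label{product}
\prod_i \Delta_i \ni (\xi_i) \mapsto \sum_i q_i \xi_i.
\end{equation}
Compose these maps with $f$, and let $V_q^\sigma$ be the sum of the resulting varifolds over all $\Delta$ of dimension $\dim \sigma + 2$. This varifold is continuous in $q \in \sigma$, and dominates the varifold of $f|_{X^\sigma \cap X_q}$. In the interior of $\sigma$, it equals the varifold of $f|_{X_q}$. Hence $\|V_q^\sigma\| \leq A$ on all of $\sigma$.

Write the points of the barycentric subdivision of $Q$ as $t = (t_\sigma)$, so that $\sum t_\sigma = 1$ and the simplices with $t_\sigma > 0$ form a chain. Define
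\begin{align*}
Q^* &= \{(q,t): \text{$q \in \sigma$ whenever $t_\sigma > 0$}\}, \\
X^* &= \{(\xi,t): \text{$\xi \in X^\sigma$ whenever $t_\sigma > 0$}\}.
\end{align*}
A chain $\sigma_0 \subset \dots \subset \sigma_j$ contributes a cell of dimension $\dim \sigma_0 + j \leq n-2$ to $Q^*$. The fiber of $X^* \to X$ over $\xi$ is the order complex of $\{\sigma: \xi \in X^\sigma\}$. This set has a least element, the carrier of $F(\xi)$, so the fiber is a cone. By the Vietoris--Begle theorem, $X^* \to X$ is an isomorphism in homology. The maps $(\xi,t) \mapsto (F(\xi),t)$ and $(\xi,t) \mapsto f(\xi)$, together with $V_{(q,t)} = \sum t_\sigma V_q^\sigma$, form the required family. \\

\begin{lemma}
\label{general.position}
Let $P$ be a compact polyhedron, and let $T: P \to \operatorname{End}(\R^j)$ be continuous. Suppose that $\operatorname{rank} T > \dim P$ on a closed set $P_0$. Then the maps $v$ such that $Tv \neq 0$ on $P_0$ form an open and dense subset of $C^0(P,\R^j)$.
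\end{lemma}

\textbf{Proof.}
Openness is clear. Let $d = \dim P$. Cover $P_0$ by finitely many subpolyhedra $P_i$ such that $L_i T$ is surjective on $P_i$ for some fixed linear map $L_i: \R^j \to \R^{d+1}$. On $P_i$, we can approximate $L_i T v$ by a map without zeros. A continuous right inverse of $L_i T$ converts this into a small change of $v$, which we extend to $P$. Treating the sets $P_i$ in turn proves density. \\

We need the waist inequality in the following form. Let $\Delta^2$ denote a fixed triangle in $\R^2$.

\begin{proposition}
\label{waist}
Let $Y$ and $P$ be compact polyhedra with $\dim P \leq m-2$, and let $F: Y \to P$ and $f: Y \to S^m$ be continuous. Suppose that there are a number $A < 4\pi$, an integer $j$, and a relatively compact set $\mathscr{T} \subset C^1(\Delta^2,S^m)$ such that each set $f(Y_p)$ is covered by the images of at most $j$ maps in $\mathscr{T}$ of total area at most $A$. Then $f$ is null-homotopic.
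\end{proposition}

\textbf{Proof.}
Fix $A_1 \in (A,4\pi)$. For $b$ in the open unit ball $\mathbb{B} \subset \R^{m+1}$ and $x \in S^m$, put $H(b,x) = (1-|b|^2)/|x-b|^2$. We claim that there are a number $r \in (0,1)$ and a continuous family of non-zero measures $\mu_p$ on $S^m$ such that
\begin{equation}
\label{barrier}
\mu_p(S^m) < A_1 < \int H(r f(\xi),x)^2 \, d\mu_p(x) \qquad \text{for all $\xi \in Y_p$}.
\end{equation}
To see this, extend the maps $\phi \in \mathscr{T}$ to a slightly larger triangle $\Delta'$, preserving relative compactness in $C^1$. Equip $\Delta'$ with the metric $h = \phi^* g_{S^m} + \lambda \, g_{\R^2}$. If $\Delta'$ is close to $\Delta^2$ and $\lambda>0$ is small, then $\area(\Delta',h) < \area(\phi) + (A_1-A)/j$ for all $\phi \in \mathscr{T}$. The metrics $h$ are equicontinuous and uniformly positive, and $\phi$ is $1$-Lipschitz with respect to $h$. Since $|x-rx'|^2 = (1-r)^2 + r|x-x'|^2$ on the sphere, rescaling by $1-r$ gives
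\[\liminf_{r \to 1} \int_{\Delta'} H(r\phi(z),\phi(\cdot))^2 \, d\mu_h \geq \int_{\R^2} \frac{4 \, dy}{(1+|y|^2)^2} = 4\pi,\]
uniformly in $\phi \in \mathscr{T}$ and $z \in \Delta^2$. Fix $r$ so that all these integrals exceed $A_1$. For a given $p$, the sum of the measures $\phi_* \mu_h$ over a covering of $f(Y_p)$ satisfies (\ref{barrier}). The same measure works for all nearby parameters. We patch these measures by a partition of unity and add a small fixed positive measure. This proves the claim.

Choose $s \in (1,2)$ so close to $2$ that the functions $G_p(b) = \int H(b,x)^s \, d\mu_p(x)$ satisfy
\begin{equation}
\label{barrier.2}
G_p(0) < A_1 < G_p(r f(\xi)) \qquad \text{for all $\xi \in Y_p$}.
\end{equation}
We give $\mathbb{B}$ the hyperbolic metric. Then $\beta = -\log H(\cdot,x)$ is a Busemann function, so $|\nabla \beta| = 1$ and $\nabla^2 \beta = \text{\rm id} - d\beta \otimes d\beta$. Consequently,
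\[\nabla^2 G_p = s \, G_p \, \big ( (s+1) \, \Sigma - \text{\rm id} \big ),\]
where $\Sigma$ is a weighted average of the tensors $d\beta \otimes d\beta$. In particular, $\Sigma$ is non-negative and has trace $1$. Moreover, the third derivative of $G_p$ along a unit speed geodesic is bounded by $C G_p$.

Fix $\theta \in (\frac{1}{3},\frac{1}{s+1})$, and put $2\gamma = s(1-(s+1)\theta) > 0$. At most two eigenvalues of $\Sigma$ are greater than or equal to $\theta$. Thus, the positive part $T = (\theta - \Sigma)_+$ has rank at least $m-1 > \dim P$. Given a continuous map $b: P \to \mathbb{B}$ and a small number $\tau > 0$, Lemma \ref{general.position} provides a continuous vector field $v$ along $b$ such that $|v - \nabla \log G_p| \leq \tau^3$ and $Tv \neq 0$. The unit vector $w = -Tv/|Tv|$ satisfies $\langle w,v \rangle \leq 0$ and $\Sigma(w,w) \leq \theta$. Therefore,
\[G_p(\exp_b(tw)) \leq (1 + \tau^3 t - \gamma t^2 + Ct^3) \, G_p(b) \qquad \text{for $0 \leq t \leq \tau$}.\]
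If $\tau$ is small, the factor on the right is at most $1+\tau^4$, and is at most $1 - \gamma \tau^2/2$ for $t=\tau$. We also require that $(1+\tau^4) \max_p G_p(0) < A_1$.

Starting from $b_0 = 0$ and repeating this step, we obtain a homotopy $b_t: P \to \mathbb{B}$ such that $G_p(b_t(p))$ stays below $A_1$ and tends to $0$ uniformly in $p$. Since $G_p(b) \geq 2^{-s} (1-|b|)^s \mu_p(S^m)$, we have $|b_t| > r$ on $P$ for large $t$. By (\ref{barrier.2}), the map $rf - b_t \circ F$ never vanishes. Normalizing it, we see that $f$ is homotopic to $-(b_t/|b_t|) \circ F$ for large $t$. This map factors through $P$, and is therefore null-homotopic. \\

We next study families which are almost optimal. Let $\Lambda = (\ell_1,\ell_2,\ell_3): \R^{m+1} \to \R^3$ be a random linear map with independent standard Gaussian entries. Let $K$ be a compact polyhedron of dimension at most two, and let $f: K \to S^m$ be piecewise smooth. Almost surely, $\Lambda f$ has no zeros, and the zero set of each subcollection of the forms $\ell_i$ is transverse to $f$ on every simplex. We put
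\[\varphi_\Lambda = \frac{\Lambda f}{|\Lambda f|}: K \to S^2.\]
By Crofton's formula, the expected number of preimages of a given point under $\varphi_\Lambda$ is $\area(f)/4\pi$. Similarly, the expected number of zeros of $\Lambda$ on a three-dimensional chain is $\pi^{-2}$ times its volume.

We call $\Lambda$ \textit{trivial} on $K$ if $\Lambda f$ has no zeros and $\varphi_\Lambda$ induces the zero map on $H_2(K)$. We call $K$ \textit{$\delta$-round} if the probability of this event is at most $\delta$. A polyhedron containing a $\delta$-round one is $\delta$-round. In a family of surfaces, a map $\Lambda$ which is trivial on $X_q$ is trivial on a regular neighborhood of $X_q$, hence on all nearby fibers. By Fatou's lemma, the set of $q$ for which $X_q$ is $\delta$-round is closed.

\begin{proposition}
\label{stability}
Given $\delta > 0$, there is a number $\eps_0 > 0$, independent of $m \geq 3$, such that the following holds for $0 < \eps \leq \eps_0$. Consider a family of surfaces $F: Y \to P$, $f: Y \to S^m$ with $\dim P \leq m-2$, $[S^m] \in f_* H_m(Y)$, and $\|V_p\| \leq 4\pi(1+\eps)$ for all $p$. Then there is a point $p$ such that $Y_p$ is $\delta$-round and $\|V_p\| \geq 4\pi(1-\eps)$.
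\end{proposition}

\textbf{Proof.}
Let $\eta > 0$ be small, depending only on $\delta$. Put $\tau = \eta/5$, $\eps_0 = \eta \tau^2$, and $A = 4\pi(1+\eps)$. Assuming that no such point exists, we deform $f$ to a map which violates Proposition \ref{waist}. We may assume that $F$ is simplicial and that $Y$ is the support of an $m$-cycle which maps to $[S^m]$. The fiber over an interior point of an $(m-2)$-simplex is then a two-cycle.

\textit{Step 1: Deformation away from finitely many parameters.} For $y \in \mathbb{B}$, let $\Phi_y$ be the conformal dilation of $S^m$ which multiplies area at $x$ by
\[\frac{1-|y|^2}{(1-\langle x,y \rangle)^2}.\]
It depends smoothly on $y$, and $\Phi_0 = \text{\rm id}$. Let $\mu_p$ be the projection of $V_p$ to $S^m$, and put
\[v_0(p) = \frac{1}{A} \int x \, d\mu_p, \qquad \Sigma(p) = \frac{1}{A} \int x \otimes x \, d\mu_p.\]
Let $\lambda_3(p)$ be the third largest eigenvalue of $\Sigma(p)$. The endomorphism $T = (\frac{1}{3}-\eta-\Sigma)_+$ has rank at least $m-1$ wherever $\lambda_3 < \frac{1}{3}-\eta$. Choose a polyhedral neighborhood $P_1$ of $\{\lambda_3 \geq \frac{1}{3}-\eta\}$ on which $\lambda_3 > \frac{1}{3}-2\eta$. Since $\operatorname{tr} \Sigma \leq 1$, the three largest eigenvalues determine a continuous family of three-planes $E_p$ over $P_1$. The orthogonal projection $\Pi_p$ onto $E_p^\perp$ satisfies
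\begin{equation}
\label{height}
\int |\Pi_p x|^2 \, d\mu_p \leq 6\eta A.
\end{equation}

By Lemma \ref{general.position}, there is a continuous map $v$ with $|v-v_0| < \eps^2$ such that $Tv \neq 0$ outside the interior of $P_1$. The bundle $E^\perp$ has rank $m-2$. After a further perturbation, its section $\Pi v$ has finitely many zeros, all in the interiors of $(m-2)$-simplices. The zeros of $Tv$ are among these points, and we call them exceptional. Near each exceptional point, we interpolate linearly from $T$ to $\Pi$, so that $T = \Pi$ in a smaller neighborhood. This creates no new zeros of $Tv$ and does not enlarge the range of $T$.

Away from the exceptional points, the unit vector $w = -Tv/|Tv|$ satisfies $\langle w,v_0 \rangle \leq \eps^2$ and $\Sigma(w,w) \leq \frac{1}{3}-\eta$. We have $(1-a)^{-2} \leq 1+2a+3a^2+5|a|^3$ for $|a| \leq \frac{1}{10}$. Hence, for $0 \leq t \leq \tau$,
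\begin{equation}
\label{dilation}
\area(\Phi_{tw} \circ f|_{Y_p}) \leq (1-t^2) \big ( \|V_p\| + (1-2\eta) A t^2 \big ) + 2A\eps^2.
\end{equation}
For $t = \tau$, the right hand side is at most $4\pi(1-\eps^2)$. We replace $f|_{Y_p}$ by $\Phi_{\tau w(p)} \circ f|_{Y_p}$ outside small balls around the exceptional points. It remains to extend this map over the ball around an exceptional point $p_0$.

If $\|V_{p_0}\| < 4\pi(1-\eps)$, then the right hand side of (\ref{dilation}) is at most $4\pi(1-\frac{\eps}{2})$ for all $t \leq \tau$ and all $p$ near $p_0$. In this case, we let $t$ decrease to $0$ as $p \to p_0$. So we may assume that $K = Y_{p_0}$ is not $\delta$-round.

\textit{Step 2: Flattening an exceptional fiber.} Write $E = E_{p_0}$, $\Pi = \Pi_{p_0}$, and $S(E) = E \cap S^m$. Let $\zeta$ be a fixed cutoff function which equals $1$ on $[0,\frac{1}{4}]$ and $0$ on $[\frac{1}{2},1]$. For $s \in [0,1]$, define
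\[\Psi_s(x) = \frac{x - s \, \zeta(|\Pi x|) \, \Pi x}{|x - s \, \zeta(|\Pi x|) \, \Pi x|}.\]
Then $|\Pi \Psi_s(x)| \leq |\Pi x|$ and $|\partial_s \Psi_s(x)| \leq C|\Pi x|$, and $d\Psi_s$ has operator norm at most $1+C|\Pi x|$. It follows from (\ref{height}) that:
\begin{itemize}
\item $\Psi_s \circ f|_K$ has area at most $4\pi+C\sqrt{\eta}$;
\item the part of $K$ where $|\Pi f| > \frac{1}{8}$ contributes at most $C\eta$ to this area;
\item the homotopy $(s,\xi) \mapsto \Psi_s(f(\xi))$ has volume at most $C\sqrt{\eta}$.
\end{itemize}
We claim that the compact set $Z = \Psi_1(f(K)) \cap S(E)$ has area at most $4\pi - \sqrt{\eta}$. Otherwise, all points of $S(E)$ outside a set of area $C\sqrt{\eta}$ would have exactly one preimage under $\Psi_1 \circ f|_K$. The random hemisphere $\{\ell_1=\ell_2=0, \, \ell_3>0\}$ meets $S(E)$ in one uniformly distributed point. By Crofton's formula, with probability at least $1-C\sqrt{\eta}$, it would meet $\Psi_1 \circ f|_K$ transversally and exactly once, and $\Lambda$ would have no zero on the homotopy. Since $K$ is a cycle, $\varphi_\Lambda$ would then have odd degree. For small $\eta$, this means that $K$ is $\delta$-round, which proves the claim.

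For each unit vector $w \in E^\perp$, we now compose $f|_K$ with the following three paths of maps.

(a) $\Phi_{tw}$, where $t$ increases from $\tau$ to $\frac{1}{2}$. We have $|\Pi v_0(p_0)| \leq \eps^2$, and $(1-a)^{-2} \leq 1+2a+8a^2$ for $|a| \leq \frac{1}{2}$. By (\ref{height}), the area is at most
\[(1-t^2)(1+\eps^2+48\eta t^2) A \leq \Big (1-\frac{\tau^2}{2} \Big ) A < 4\pi.\]

(b) $\Phi_{w/2} \circ \Psi_s$, where $s$ increases from $0$ to $1$. The area is at most $\frac{3}{4} A + C\sqrt{\eta} < 4\pi$.

(c) $\Phi_{tw} \circ \Psi_1$, where $t$ decreases from $\frac{1}{2}$ to $0$. By the claim, the set $\Psi_1(f(K))$ is covered by finitely many triangles in $S(E)$ of total area at most $4\pi - \frac{1}{2}\sqrt{\eta}$, together with finitely many smooth triangles of total area at most $C\eta$. The area factor of $\Phi_{tw}$ is at most $1$ on $S(E)$, and at most $3$ everywhere. So the images of these triangles have total area at most $4\pi - \frac{1}{2}\sqrt{\eta} + C\eta < 4\pi$.

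Over a small ball around $p_0$, the maps (\ref{product}) identify each fiber with $K$. On the outer half of the ball, we deform $f|_{Y_p}$ radially to $f|_K$, and we deform $w(p) \in E_p^\perp$ to a unit vector in $E^\perp$. If the ball is small enough, this changes areas by less than $\eps^2$. On the inner half, we run through (a), (b), (c) along each radius. The final map does not depend on $w$, so the result is continuous at $p_0$.

We have constructed a map which is homotopic to $f$ and satisfies the hypotheses of Proposition \ref{waist}. This contradicts $[S^m] \in f_* H_m(Y)$. \\

We now turn to the double cover. Let $\Theta: K \to S^m$ be piecewise smooth, where $K$ is a compact polyhedron of dimension at most two. Fix a point $o \in S^m$, put $K^\circ = \{\Theta \neq o\}$, and let $\psi: K^\circ \to \RP^k$ be piecewise smooth. Let $L$ be the pull-back of the tautological line bundle under $\psi$, and put $\Gamma_i = \{\ell_i \circ \Theta = 0\}$. We say that $(\ell_1,\ell_2,\ell_3)$ is \textit{good} for $K$ if
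\begin{itemize}
\item[(i)] $\ell_i(o) \neq 0$ for each $i$, and $L$ is trivial over $\Gamma = \Gamma_1 \cup \Gamma_2 \cup \Gamma_3$;
\item[(ii)] for each $i$, the two sets $\Gamma_i \cap \Gamma_j$, $j \neq i$, are non-empty and lie in one and the same component of $\Gamma_i$.
\end{itemize}
Denote by $J$ the area element of $\Theta$, and by $I = |d\Theta \wedge d\psi|$ the mixed area element. That is, $I^2 = \sum_{a,b} |d\Theta^a \wedge d\psi^b|^2$ in orthonormal frames.

\begin{lemma}
\label{good.triples}
There is an absolute constant $\delta > 0$ with the following property. Suppose that $0 < \eps \leq \delta$, that $K$ is $\delta$-round with respect to $\Theta$, and that
\begin{equation}
\label{excess}
\int_K J \leq 4\pi(1+\eps), \qquad \int_{K^\circ} \Big ( \sqrt{J^2 + 10^{-3} \eps \, I^2} - J \Big ) \leq 8\pi\eps.
\end{equation}
Then $(\ell_1,\ell_2,\ell_3)$ is good with probability greater than $\frac{99}{100}$.
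\end{lemma}

\textbf{Proof.}
In this proof, $o(1)$ stands for a bound which depends only on $\delta$ and tends to $0$ with $\delta$. Let $\varphi = \Lambda\Theta/|\Lambda\Theta|$, and let $N(a)$ be the number of preimages of $a \in S^2$. For fixed $a$, we have $\mathbb{E} N(a) \leq 1+\delta$ and $\mathbb{P}(N(a)=0) \leq \delta$. Therefore,
\begin{equation}
\label{multiplicity}
\mathbb{E} (N(a)-1)_+ \leq 2\delta.
\end{equation}
Let $K_\Lambda$ be the set of points $\xi$ with $N(\varphi(\xi)) \geq 2$, and put $\omega(\xi) = \mathbb{P}(\xi \in K_\Lambda)$. By (\ref{multiplicity}) and the area formula, the expected area of $\varphi|_{K_\Lambda}$ is at most $16\pi\delta$. At a point where $J \neq 0$, the area element of $\varphi$ is $J$ times the random variable
\[\nu = |\det(g_0,g_1,g_2)| \, |g_0|^{-3},\]
where $g_0,g_1,g_2$ are independent standard Gaussian vectors in $\R^3$. For each $t>0$, we have $\omega \leq \mathbb{P}(\nu < t) + t^{-1} \, \mathbb{E}(\nu \, 1_{K_\Lambda})$. Taking $t = \sqrt{\delta}$ gives $\int_K \omega J = o(1)$.

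Put $\hat{J} = \sqrt{J^2+10^{-3}\eps I^2}$. Then $10^{-3} \eps I^2 = (\hat{J}-J)(\hat{J}+J)$. By (\ref{excess}) and the Cauchy--Schwarz inequality,
\[\int_{K^\circ} \sqrt{\omega} \, I \leq C \Big ( \int_{K^\circ} \omega \, (\hat{J}+J) \Big )^{\frac{1}{2}} \leq C \Big ( 2\int_K \omega J + 8\pi\eps \Big )^{\frac{1}{2}} = o(1).\]
Composing $\Lambda$ with a rotation of $\R^3$ changes neither its law nor the set $K_\Lambda$. Averaging over rotations and applying the coarea formula, we find
\[\mathbb{E} \operatorname{length}(\psi|_{\Gamma \cap K_\Lambda}) \leq C \, \mathbb{E} \int_{K^\circ \cap K_\Lambda} |d\varphi \wedge d\psi|.\]
Now $|d\varphi \wedge d\psi| \leq |\Lambda\Theta|^{-1} |\Lambda \, d\Theta \wedge d\psi|$. The two factors are independent because $d\Theta \perp \Theta$, and their mean squares are $1$ and $3I^2$. Hence
\[\mathbb{E} \operatorname{length}(\psi|_{\Gamma \cap K_\Lambda}) \leq C \int_{K^\circ} \sqrt{\omega} \, I = o(1).\]

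The coordinate planes divide $S^2$ into an octahedron, and $\Gamma$ is the preimage of its one-skeleton. Almost surely, $\Gamma$ is a finite graph, and $\Lambda o/|\Lambda o|$ lies in the interior of a face. With probability $1-o(1)$, we have in addition:
\begin{itemize}
\item $\varphi$ has odd degree on some two-cycle $z$ of $K$;
\item each of the six vertices has exactly one preimage;
\item $\operatorname{length}(\psi|_{\Gamma \cap K_\Lambda}) < \pi$.
\end{itemize}
We show that such a triple is good. For each closed edge $e$ of the octahedron, $z_e = z \cap \varphi^{-1}(e)$ is a one-chain whose boundary consists of the preimages of the two endpoints. This implies (ii).

An embedded circle in $\varphi^{-1}(e)$ is mapped to an interval, so all but at most two of its points lie in $K_\Lambda$. Its image in $\RP^k$ is shorter than $\pi$, hence contractible. Thus, $w_1(L)$ vanishes on each set $\varphi^{-1}(e)$. These sets meet only in the six preimages of the vertices. Modulo cycles contained in them, every one-cycle in $\Gamma$ therefore has the form $\sum a_e z_e$, where $\sum a_e e$ is a cycle. The latter bounds a union $B$ of faces which does not contain $\Lambda o/|\Lambda o|$. Then $\sum a_e z_e$ is the boundary of the chain $z \cap \varphi^{-1}(B) \subset K^\circ$. So $w_1(L)$ vanishes on $H_1(\Gamma)$, and (i) follows. \\

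\begin{proposition}
\label{line.bundle}
Consider a family of surfaces $F: X \to Q$, $\Theta: X \to S^m$, and a real line bundle $L$ over $X^\circ = \{\Theta \neq o\}$. Let $U \subset Q$ be a closed set such that, for each $q \in U$, a random triple is good for $X_q$ with probability greater than $\frac{99}{100}$. Let $L_0$ be a real line bundle over a closed set $Q_0 \subset Q$ such that $F^* L_0 \cong L$ over $X^\circ \cap F^{-1}(Q_0)$. Then $L_0$ extends to a line bundle over $Q_0 \cup U$.
\end{proposition}

\textbf{Proof.}
Fix a metric on $L$. A \textit{marking} is a Borel map $\ell \mapsto \sigma_\ell$, with countably many values, from linear forms to continuous sections of $L$. For given $q$, we write $\Gamma_i = X_q \cap \{\ell_i \circ \Theta = 0\}$. A pair $(\ell_1,\ell_2)$ is \textit{compatible} with $\sigma$ at $q$ if $\ell_i(o) \neq 0$ and $\sigma_{\ell_i}$ has no zero on $\Gamma_i$ for $i=1,2$, and $\langle \sigma_{\ell_1},\sigma_{\ell_2} \rangle > 0$ on $\Gamma_1 \cap \Gamma_2$. By compactness, this is an open condition on $q$. Let $O_\sigma$ be the set of $q \in U$ at which a random pair is compatible with probability greater than $\frac{99}{100}$. By Fatou's lemma, $O_\sigma$ is open in $U$.

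We first show that these sets cover $U$. Given $q \in U$, fix $\ell_3$ such that $(\ell_1,\ell_2,\ell_3)$ is good with conditional probability greater than $\frac{99}{100}$. Choose a nowhere vanishing section $s$ over $\Gamma_3$, and a sequence of sections of $L$ which is dense for locally uniform convergence. Let $\sigma_{\ell_1}$ be the first member of the sequence which has no zero on $\Gamma_1$ and is a positive multiple of $s$ at each point of $\Gamma_1 \cap \Gamma_3$. If there is none, let $\sigma_{\ell_1} = 0$. This defines a marking. If $(\ell_1,\ell_2,\ell_3)$ is good, then $L$ has a trivialization over $\Gamma$ in which $s$ is positive on $(\Gamma_1 \cup \Gamma_2) \cap \Gamma_3$. In particular, $\sigma_{\ell_i}$ has no zero on $\Gamma_i$ for $i=1,2$. By (ii), both sections are positive on $\Gamma_1 \cap \Gamma_2$. Hence $q \in O_\sigma$.

Next, let $q \in O_\sigma \cap O_{\sigma'}$. Let $p_\pm(q)$ be the probability that $\pm \langle \sigma_{\ell_1},\sigma'_{\ell_1} \rangle > 0$ everywhere on $\Gamma_1 \cap \Gamma_2$. These functions are lower semicontinuous. Both events occur only if $\Gamma_1 \cap \Gamma_2$ is empty, so $p_+ + p_- \leq 1.01$. Take four independent forms. With probability at least $0.96$, the triples $(\ell_1,\ell_2,\ell_3)$ and $(\ell_1,\ell_3,\ell_4)$ are good, and $(\ell_1,\ell_3)$ is compatible with both markings. In this case, $\langle \sigma_{\ell_1},\sigma'_{\ell_1} \rangle$ has a constant sign on $\Gamma_1 \cap (\Gamma_2 \cup \Gamma_3)$, and $\langle \sigma_{\ell_3},\sigma'_{\ell_3} \rangle$ has the same sign on $\Gamma_3 \cap (\Gamma_1 \cup \Gamma_4)$. Since $(\ell_1,\ell_2)$ and $(\ell_3,\ell_4)$ are independent, we obtain $p_+^2+p_-^2 \geq 0.96$. So exactly one of the numbers $p_\pm(q)$ exceeds $0.9$.

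The corresponding sign is a locally constant function $s_{\sigma\sigma'}$ on $O_\sigma \cap O_{\sigma'}$. Three events of probability greater than $0.9$ have a common outcome with $\Gamma_1 \cap \Gamma_2 \neq \emptyset$. Therefore, $s_{\sigma\sigma'} \, s_{\sigma'\sigma''} = s_{\sigma\sigma''}$. This cocycle defines a line bundle over $U$.

Finally, take a nowhere vanishing section of $L_0$ over a small closed neighborhood in $Q_0$. Pull it back, extend it to a continuous section of $L$, and regard the result as a marking $\sigma$ which does not depend on $\ell$. Then $O_\sigma$ contains all points of $U$ in this neighborhood. For two such markings, $s_{\sigma\sigma'}$ is the sign of the transition function of $L_0$. Our bundle is thus isomorphic to $L_0$ over $U \cap Q_0$, and the two can be glued. \\

We are now ready to construct the metric. Let $\delta$ be as in Lemma \ref{good.triples}, and let $\eps_0$ be the corresponding constant in Proposition \ref{stability}. Put $\kappa_0 = \frac{1}{5} \min \{\delta,\eps_0,\frac{1}{100}\}$.

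\begin{proposition}
\label{band}
Suppose that $k \geq 2$ and $\kappa = \frac{k+2}{n} \leq \kappa_0$. Put $m = n-k-1$. Then there is a metric
\[g = \rho_1(t)^2 \, g_{S^m} + \rho_2(t)^2 \, g_{\RP^k} + \lambda^2 \, dt^2\]
on $\Omega = S^m \times \RP^k \times [-2,7]$ such that $R_g > n(n-1)$, the functions $\rho_1,\rho_2$ are constant near each end, and every closed connected Riemannian $n$-manifold $(M,g)$ which contains $\Omega$ as a domain satisfies $\mathscr{W}(M,g) \geq 4\pi(1+\kappa)$.
\end{proposition}

\textbf{Proof.}
\textit{Step 1: The metric.} Choose smooth monotone functions with
\[\rho_1 = \begin{cases} 1-\kappa & \text{for $t \leq 3$,} \\ 1+4\kappa & \text{for $t \geq 4$,} \end{cases} \qquad \rho_2 = \begin{cases} \rho_0 & \text{for $t \leq 2$,} \\ \sqrt{\kappa/80} & \text{for $t \geq 3$.} \end{cases}\]
We will take $\rho_0$ large, and then $\lambda$ large. As $\lambda \to \infty$, the scalar curvature converges uniformly to $m(m-1) \rho_1^{-2} + k(k-1) \rho_2^{-2}$. We have $m-1 = (1-\kappa)n$ and $k(k-1) \geq \frac{1}{8} \kappa^2 n^2$. So the limit exceeds $n^2$ for $t \leq 3$. For $t \geq 3$, it exceeds
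\[n^2 \, \Big ( \frac{(1-\kappa)^2}{(1+4\kappa)^2} + 10\kappa \Big ) \geq n^2.\]
Thus $R_g > n(n-1)$ for large $\lambda$.

\textit{Step 2: A family of maps to a sphere.} Slices may have large diameter, so we localize them with the help of additional parameters. Choose an embedding $\iota: \RP^k \to \R^{N-1}$ whose normal injectivity radius exceeds $2$. Let $\chi$ be a cutoff function which equals $1$ for $t \leq 1$ and $0$ for $t \geq 2$. Write $x$ and $\psi$ for the projections from $\Omega$ to $S^m$ and $\RP^k$, and put
\[h = (t, \, \chi(t) \, \iota \circ \psi): \Omega \to \R^N.\]
Let $\theta: [0,\infty) \to [0,\pi]$ be smooth and non-decreasing, with $\theta(r) = r$ near $0$, $\theta = \frac{\pi}{2}$ near $\frac{1}{2}$, and $\theta = \pi$ on $[1,\infty)$. Fix $e \in S^m$, and define a smooth map $\Xi: S^m \times \R^N \to S^{m+N}$ by
\[\Xi(x,y) = \begin{cases} \big ( \cos \theta(|y|) \, x, \, \sin \theta(|y|) \, \frac{y}{|y|} \big ) & \text{if $|y| \leq \frac{1}{2}$,} \\ \big ( \cos \theta(|y|) \, e, \, \sin \theta(|y|) \, \frac{y}{|y|} \big ) & \text{if $|y| \geq \frac{1}{2}$.} \end{cases}\]
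This map is $1$-Lipschitz in $x$, and equals $o = (-e,0)$ for $|y| \geq 1$. The point $(e,0)$ is a regular value with exactly one preimage.

Let $D = [0,5] \times D'$, where $D' \subset \R^{N-1}$ is a large cube centered at the origin. For $c \in D$, define $\Theta_c: M \to S^{m+N}$ by $\Theta_c = \Xi(x,h-c)$ on $\Omega$ and $\Theta_c = o$ elsewhere. These maps are smooth. If $\rho_0$ and $\lambda$ are large, then $dh$ is arbitrarily small, and we obtain
\begin{equation}
\label{lipschitz}
\Theta_c^* \, g_{S^{m+N}} \leq (1+\kappa) \, g_{S^m} + \tfrac{1}{2} (\rho_2^2 \, g_{\RP^k} + \lambda^2 dt^2)
\end{equation}
on $\Omega$, for all $c \in D$. We fix $\rho_0$ and $\lambda$ accordingly. Put $\eps = 5\kappa$ and $\hat{g} = (1+\kappa)(1-\kappa)^{-2} g$. Then
\begin{equation}
\label{domination}
\hat{g} \geq \Theta_c^* \, g_{S^{m+N}} + 10^{-3} \eps \, \psi^* g_{\RP^k} \qquad \text{on $\Omega$}.
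\end{equation}

We divide $\partial D$ into three parts. Let $\mathscr{N} \subset D'$ be a compact piecewise linear domain which lies in the open $2$-neighborhood of $\iota(\RP^k)$ and contains the closed $1$-neighborhood in its interior. Put $D_0 = \{0\} \times \mathscr{N}$ and $D_1 = \{5\} \times D'$, and let $D_2$ be the closure of the rest of $\partial D$. Then $\Theta_c \equiv o$ for $c \in D_2$. Let $L_0$ be the pull-back of the tautological bundle under the nearest point projection $D_0 \to \RP^k$.

\textit{Step 3: The round slices.} Suppose that $\mathscr{W}(M,g) < 4\pi(1+\kappa)$. Lemma \ref{regularization} gives a family $F: X \to Q$, $f: X \to M$ with $\|V_q\| \leq 4\pi(1+\kappa)$, and a class $z \in H_n(X)$ with $f_* z = [M]$. We obtain a family of surfaces in $S^{m+N}$ by setting
\[\tilde{X} = X \times D, \qquad \tilde{Q} = Q \times D, \qquad \tilde{F} = F \times \text{\rm id},\]
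\[\Theta(\xi,c) = \Theta_c(f(\xi)), \qquad \tilde{V}_{(q,c)} = (\Theta_c)_\# V_q.\]
Let $L$ be the pull-back of the tautological bundle to $\{\Theta \neq o\}$ under $\psi \circ f$. The mass of $V_q$ with respect to $\hat{g}$ is at most
\[4\pi \, \frac{(1+\kappa)^2}{(1-\kappa)^2} \leq 4\pi(1+\eps).\]
By (\ref{domination}), the same bound holds for $\|\tilde{V}_{(q,c)}\|$. Consider the closed set
\[U = \{p \in \tilde{Q}: \text{$\tilde{X}_p$ is $\delta$-round and $\|\tilde{V}_p\| \geq 4\pi(1-\eps)$}\}.\]
On every two-plane, the area element of $\hat{g}$ is at least that of $\Theta_c$. If $(q,c) \in U$, then the integral of the difference with respect to $V_q$ is at most $8\pi\eps$. The same is then true of its integral over $X_q$. By (\ref{domination}) and the Cauchy--Binet formula, the slice $\tilde{X}_{(q,c)}$ satisfies (\ref{excess}). So Lemma \ref{good.triples} applies to every slice over $U$.

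If $c = (0,c') \in D_0$, then at each point where $\Theta_c \neq o$ we have $|t| < 1$ and $|\iota \circ \psi - c'| < 1$. The straight line homotopy from $\iota \circ \psi$ to $c'$ shows that $L \cong \tilde{F}^* L_0$ there. By Proposition \ref{line.bundle}, $L_0$ extends from $Q \times D_0$ to $(Q \times D_0) \cup U$.

If $c \in D_1$, then $\Theta_c = o$ outside the region $4 \leq t \leq 6$. By (\ref{lipschitz}),
\[\|\tilde{V}_{(q,c)}\| \leq 4\pi \, \frac{(1+\kappa)^2}{(1+4\kappa)^2} < 4\pi(1-\eps).\]
Hence $Q \times D_1$ is disjoint from $U$, and we may extend $L_0$ by the trivial bundle over $Q \times D_1$. We extend it further to a compact polyhedral neighborhood $W$ of $U \cup (Q \times D_0) \cup (Q \times D_1)$ in $\tilde{Q}$.

\textit{Step 4: The contradiction.} Let $\beta = w_1(L_0)^k \in H^k(W)$, and let $\alpha \in H^{k+1}(\tilde{Q},W)$ be its coboundary. Let $u$ be the generator of $H^{m+N}(S^{m+N},o)$. We have $\Theta^* u \in H^{m+N}(\tilde{X},X \times D_2)$. Since $\beta$ vanishes on $Q \times D_1$, we obtain
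\begin{align*}
\langle \tilde{F}^* \alpha \cup \Theta^* u, \, z \times [D] \rangle
&= \langle \tilde{F}^* \beta \cup \Theta^* u, \, z \times [D_0] \rangle \\
&= \langle w_1(L_0)^k \cup \Theta^* u, \, [M \times D_0] \rangle.
\end{align*}
In the last line, $\Theta$ is regarded as a map on $M \times D_0$. The preimage of the regular value $(e,0)$ is the set $\{x=e, \, t=0, \, c' = \iota \circ \psi\}$. This is a copy of $\RP^k$ on which $L_0$ is the tautological bundle. Consequently,
\begin{equation}
\label{degree}
\langle \Theta^* u, \, \tilde{F}^* \alpha \cap (z \times [D]) \rangle = 1.
\end{equation}

Triangulate $\tilde{Q}$ so that $W$ is a subcomplex, and let $W'$ be the union of $W$ and the $k$-skeleton. Let $P$ be the union of those simplices of the barycentric subdivision which are disjoint from $W'$. Then
\[\dim P \leq (n-2+N) - (k+1) = m+N-2,\]
and $\tilde{Q} \setminus P$ deformation retracts to $W'$. Since $H^{k+1}(W',W) = 0$, the class $\alpha$ comes from $H^{k+1}(\tilde{Q},\tilde{Q} \setminus P)$. The cap product in (\ref{degree}) therefore comes from $H_{m+N}(Y,Y_2)$, where $Y = \tilde{F}^{-1}(P)$, $P_2 = P \cap (Q \times D_2)$, and $Y_2 = \tilde{F}^{-1}(P_2)$.

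Over $P_2$, we have $\Theta = o$ and $\tilde{V} = 0$. We attach a second copy of $Y \to P$ along $Y_2 \to P_2$, and set $\Theta = o$ and $\tilde{V} = 0$ on it. By (\ref{degree}), the doubled family carries the fundamental class of $S^{m+N}$. Proposition \ref{stability} yields a parameter $p$ with a $\delta$-round fiber and $\|\tilde{V}_p\| \geq 4\pi(1-\eps)$. This point must lie in the original copy of $P$, and hence in $P \cap U$. But $U \subset W$ is disjoint from $P$. This contradiction proves the proposition. \\

To finish the proof of Theorem \ref{theorem.1}, let $n \geq 5/\kappa_0$ and $k = \lfloor \kappa_0 n \rfloor - 2$. Then $k \geq 2$ and $\frac{1}{2} \kappa_0 \leq \kappa \leq \kappa_0$. The metric in Proposition \ref{band} is a product near the boundary, so it defines a smooth metric on the double $M = S^m \times \RP^k \times S^1$. This metric satisfies $R_g > n(n-1)$ and $\mathscr{W}(M,g) \geq 4\pi + 2\pi\kappa_0$.

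\section{Proof of Theorem \ref{theorem.2}}

Let $n \geq 5/\kappa_0$, and let $\Omega$ be the band of Proposition \ref{band} for $k=3$. Thus $m = n-4$ and $\kappa = \frac{5}{n}$. It suffices to find a metric on $M$ which contains $\Omega$ and has scalar curvature greater than $n(n-1)$.

\begin{lemma}
\label{caps}
Let $B$ be the unit disk bundle of $TS^2$, so that $\partial B = \RP^3$. The metric on $\Omega$ extends to a metric with $R_g > n(n-1)$ on the closed manifold
\[M_0 = (D^{m+1} \times \RP^3) \cup \Omega \cup (S^m \times B).\]
\end{lemma}

\textbf{Proof.}
At the end $t=-2$, we have $m(m-1) \rho_1^{-2} > n^2$. We cap off the cylinder over $S^m$ by a hemisphere of radius $\rho_1$. The warping function is $C^1$ and piecewise smooth, and can be smoothed so that the scalar curvature remains greater than $n^2$. We then take the product with the second factor.

Now consider the end $t=7$. Write $g_{\RP^3} = \sigma_1^2+\sigma_2^2+\sigma_3^2$ in a left-invariant coframe, where $\sigma_1$ is dual to the Hopf circles. These circles have length $\pi$. Let $\phi(r)$, $r \geq 0$, be a smooth concave function which equals $2r$ near $0$ and $1$ for large $r$. Then
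\[dr^2 + \phi(r)^2 \sigma_1^2 + \sigma_2^2 + \sigma_3^2\]
defines a smooth metric on $B$ which is a product near the boundary. Its scalar curvature is $8 - 2\phi^2 - 2\phi''/\phi \geq 6$. We multiply this metric by $\rho_2(7)^2$, and take the product with the sphere of radius $\rho_1(7)$. The scalar curvature of the resulting cap is at least that of $\Omega$ at $t=7$. \\

We use the surgery theorem in the following form (see \cite{Gromov-Lawson} and \cite{Baer-Dahl}). Suppose that a closed Riemannian manifold has scalar curvature greater than a constant $a$. Then the result of a surgery of codimension at least three has a metric with the same property, which agrees with the original metric outside a prescribed neighborhood of the surgery sphere.

\begin{proposition}
\label{sphere}
There is a metric on $S^n$ which contains $\Omega$ and satisfies $R_g > n(n-1)$.
\end{proposition}

\textbf{Proof.}
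The manifold $M_0 = \partial(D^{m+1} \times B)$ is the sphere bundle of $TS^2 \oplus \R^{m+1}$. This vector bundle is trivial, so $M_0$ is diffeomorphic to $S^2 \times S^{n-2}$. The product of a point of $S^m$ with the zero section of $B$ is a section of the sphere bundle which is disjoint from $\Omega$. Since $\pi_2(S^{n-2}) = 0$, it is isotopic to a constant section. Surgery on it, with the product framing, has codimension $n-2$ and produces $S^n$. The assertion follows from Lemma \ref{caps} and the surgery theorem. \\

Finally, rescale a metric of positive scalar curvature on $M$ so that its scalar curvature exceeds $n(n-1)$. Form the connected sum with the sphere of Proposition \ref{sphere} at a point outside $\Omega$. By the surgery theorem, we obtain a metric $g$ on $M$ which contains $\Omega$ and satisfies $R_g > n(n-1)$. Proposition \ref{band} gives $\mathscr{W}(M,g) \geq 4\pi(1+\frac{5}{n})$, and Theorem \ref{theorem.2} is proved.

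\end{document}
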